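\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sF}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[An Ellingsrud--Peskine theorem]{An Ellingsrud--Peskine theorem in every dimension and every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field, a smooth $n$-fold of large degree in $\PP^{n+c}$, $2\le c\le n$, has general linear sections of dimension $n-c+2$ that are of general type. The degree bound depends only on $n$, and in $\PP^{2n}$ we may allow a number of double points proportional to the square of the degree. We also show that smooth rational surfaces in $\PP^4$ have degree at most $90$ in every characteristic.
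\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ellingsrud and Peskine \cite{EP}, the smooth complex surfaces in $\PP^4$ that are not of general type form finitely many families. Braun and Fl{\o}ystad \cite{BF} bounded their degree by $105$, and Decker and Schreyer \cite{DS} by $52$. Finiteness was extended to codimension two in \cite{BOSS}, to $n$-folds in $\PP^{2n-2}$ by Schneider \cite{Sc}, and to other ambient varieties by Ciliberto and Di Gennaro \cite{CD}. Much less is known in $\PP^{2n}$. For threefolds in $\PP^6$ with hyperplane section $S$, Sabatino \cite{Sa} obtained a bound if $S$ is ruled, and Aprodu and Toma \cite{AT} obtained one if the threefold is rationally connected and $K_S^2\le 9$. Both theorems exclude threefolds on a fourfold of small degree, a case which Sabatino treats under further hypotheses.

All of this concerns characteristic $0$. Examples, however, are often found over small finite fields and lifted afterwards, as in the work of v.~Bothmer, Erdenberger and Ludwig \cite{BEL}. We know of no earlier degree bound over these fields.

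Our main result, Theorem \ref{t-main}, holds over every algebraically closed field. It says that if $X\subset\PP^{n+c}$ is a smooth $n$-fold with $2\le c\le n$, and its degree $d$ exceeds a constant depending only on $n$, then the general linear section of $X$ of dimension $n-c+2$ is of general type. For $c=2$ this section is $X$ itself, and we obtain the finiteness theorems of \cite{EP} and \cite{BOSS} uniformly in the characteristic. For $c=n$ we obtain the results of \cite{Sa} and \cite{AT} in every dimension and without their restrictions. In that case $X$ may even have $\varepsilon d^2$ double points. So a surface of large degree that is not of general type not only fails to embed in $\PP^4$: its general projection to $\PP^4$ has more than $\varepsilon d^2$ double points.

We do not prove the expected stronger statement that $X$ itself is of general type when $c\ge3$. Also, our explicit bound for surfaces does not improve on \cite{DS} in characteristic $0$.

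The division of the proof into two steps comes from \cite{EP}, and positivity of the normal bundle is used as in \cite{Sc}. First one places $X$ on an $(n+1)$-fold $V$ of small degree. Then one shows that the curve sections of $X$ have almost the largest genus possible on $V$, and sums their cohomology over all twists. Versions of the second step in codimension two are in \cite{EP}, \cite{BF}, \cite{BOSS} and \cite{EFG}. The new ingredient is Proposition \ref{p-bezout}, which supplies the genus estimate in higher codimension, however singular $V$ may be.

Section \ref{s-genus} contains the first step and Section \ref{s-canonical} the second. Section \ref{s-bound} gives the bound $90$ for surfaces by a separate argument. Section \ref{s-lift} shows that in large characteristic all these surfaces lift.

\section{The sectional genus}\label{s-genus}

The ground field is algebraically closed, and no constant in this paper depends on it. Let $X$ be a smooth irreducible projective variety of dimension $n$ and let $2\le c\le n$. We call an unramified morphism $f\colon X\to\PP^{n+c}$ \emph{admissible} if it is an embedding, or if $c=n$ and it is an embedding over the complement of a finite subset of $\PP^{2n}$. By a dimension count, the general projection of a smooth $n$-fold to $\PP^{2n}$ is admissible.

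Fix an admissible $f$. Let $H$ be the hyperplane class, $d=H^n$, and $N$ the normal bundle of $f$. The bundle $N(-1)$ is globally generated, so
\[
A:=c_1(N)=K_X+(n+c+1)H
\]
is ample. We put
\[
a_i=A^iH^{n-i},\qquad 2\nu=d^2-c_c(N)H^{n-c}.
\]
For an embedding, the self-intersection formula gives $c_c(N)=dH^c$ and $\nu=0$. For $c=n$, the number $\nu$ counts the double points of $f$ \cite[\S9.3]{Fu}.

Let $X=X_n\supset\dots\supset X_1=C\supset X_0=\Gamma$ be cut out by a general flag of linear spaces. By Bertini's theorem for unramified maps, the $X_j$ are smooth, and irreducible for $j\ge1$. For $j<n$ they are embedded by $f$. By adjunction, the genus $\pi$ of $C$ satisfies
\begin{equation}\label{e-genus}
a_1=2\pi-2+(c+2)d .
\end{equation}

We use three standard facts, all valid in any characteristic. Let $D,D'$ be nef divisors on an integral projective variety of dimension $m$.
\begin{enumerate}
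\item[(KT)] The sequence $D^iD'^{\,m-i}$ is log-concave (Khovanskii, Teissier; see \cite[\S1.6]{La}).
\item[(S)] If $D^m>mD^{m-1}D'$, then $D-D'$ is big (Siu; see \cite[Theorem 2.2.15]{La}).
\item[(P)] Schur polynomials in the Chern classes of a globally generated bundle have nonnegative degree against powers of $D$ \cite[Example 12.1.7]{Fu}. By Pieri's rule this applies to products of Chern classes and to $c_1^j-c_j$.
\end{enumerate}

\begin{prop}\label{p-large}
Let $t\ge0$ be an integer and $Y=X_{n-c+2}$. If $\nu\le d^2/4$ and $K_Y-tH$ is not big, then
\[
a_1\ge \frac{d^2}{2M^{c-1}},\qquad\text{where } M=n(t+n+3).
\]
\end{prop}

\begin{proof}
Put $m=n-c+2$ and $r_i=a_i/a_{i-1}$. By (KT) we have $r_1\ge\dots\ge r_n$. Since $K_Y-tH$ is the restriction of $A-(t+n+3)H$, (S) gives $r_m\le M$. By (P),
\[
a_n\ge c_c(N)A^{n-c}=\Bigl(d-\frac{2\nu}{d}\Bigr)a_{n-c}\ge\frac d2\,a_{n-c}.
\]
Hence $d/2\le r_{m-1}r_m\cdots r_n\le r_1M^{c-1}$, and $a_1=dr_1$.
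\end{proof}

Next we recall Halphen's bound, with a proof that does not use the uniform position principle. Notice that a hypersurface of minimal degree containing an integral variety is integral, and is smooth at the general point of that variety. Indeed, its equation is irreducible, so it has a nonzero partial derivative, and this has smaller degree.

\begin{lem}\label{l-halphen}
Let $C\subset\PP^3$ be a smooth irreducible curve of degree $d$ and genus $\pi$. If $C$ lies on an integral surface $F$ of degree $s$ that is smooth at the general point of $C$, then
\[
2\pi-2\le d^2/s+(s-4)d .
\]
\end{lem}

\begin{proof}
Let $F'$ be the minimal resolution of the normalization of $F$. Write $K_{F'}=(s-4)H-\Delta$, with $\Delta$ supported over the singular locus of $F$. The image of $\Delta$ on the normalization is the conductor, and $-\Delta$ is nef on the exceptional curves. So $\Delta$ is effective by the negativity lemma. The strict transform $C'$ of $C$ is isomorphic to $C$ and is not a component of $\Delta$. Therefore $2\pi-2\le C'^2+(s-4)d$. The Hodge index theorem gives $C'^2\le d^2/s$.
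\end{proof}

\begin{prop}\label{p-V}
For $0<\eta\le1$ there is a number $d_1(n,\eta)$ with the following property. If $a_1\ge\eta d^2$ and $d\ge d_1$, then $f(X)$ lies on an integral variety of dimension $n+1$ and degree at most $(2/\eta)^{c-1}$.
\end{prop}

\begin{proof}
Let $p\colon\PP^{n+c}\dashrightarrow\PP^{n+2}$ be a general linear projection, and let $F$ be a hypersurface of minimal degree $s$ containing $p(f(X))$. Restricting successively to the $X_j$ gives $h^0(\sO_X(i))\le d\binom{i+n}{n}$. This is less than $\binom{i+n+2}{n+2}$ for $i=\lfloor(n+2)\sqrt d\rfloor$. Hence $s\le(n+2)\sqrt d$.

A general $\PP^{c+1}$ through the center of $p$ is a general $\PP^{c+1}$, and the center is general inside it. So $p$ embeds the corresponding curve section in a general $\PP^3\subset\PP^{n+2}$. By Bertini's theorem, Lemma \ref{l-halphen} applies to this curve and $F\cap\PP^3$. With \eqref{e-genus} we get
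\[
\eta d^2\le d^2/s+(s+c-2)d\le d^2/s+(n+2)d^{3/2}+nd .
\]
Thus $s\le2/\eta$ for large $d$.

Now let $V'\supset f(X)$ be integral of dimension at least $n+2$. For general $p$ the restriction $p|_{V'}$ is dominant, so the cone over $F$ does not contain $V'$. Some component of their intersection contains $f(X)$. It has dimension $\dim V'-1$ and degree at most $(2/\eta)\deg V'$. Start with $V'=\PP^{n+c}$ and do this $c-1$ times.
\end{proof}

\section{The canonical divisor}\label{s-canonical}

Suppose that $f(X)$ lies on an integral variety $V$ of dimension $n+1$ and degree $\sigma$, and that $d>\sigma^2$. The linear space that cuts out $\Gamma$ meets $V$ in an integral curve $B$ of degree $\sigma$. Since $B$ has fewer than $\sigma^2$ singular points, it is smooth at some point of $\Gamma$. Hence $V$ is smooth at the general point of $f(X)$.

\begin{prop}\label{p-bezout}
In this situation $\sigma a_1\ge d^2-2\nu$.
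\end{prop}

\begin{proof}
After cutting with a general $\PP^{2c}$ we may assume $n=c$. Let $U\subset X$ be a dense open set over whose image $f$ is an embedding and along whose image $V$ is smooth. On $U$ the normal bundle of $V$ is a quotient of $N$ of rank $n-1$. Let $\rho\colon\tilde X\to X$ be the closure of the corresponding section of the Grassmann bundle of $N$. On $\tilde X$ we have an exact sequence of vector bundles
\[
0\to L\to\rho^*N\to Q\to0
\]
with $L$ of rank one. Since $Q$ is globally generated, (P) gives
\begin{equation}\label{e-nash}
d^2-2\nu=\bigl(\rho^*A-c_1(Q)\bigr)c_{n-1}(Q)\le\rho^*A\cdot c_{n-1}(Q).
\end{equation}

Choose $k$ such that $kA$ is very ample, and let $Z\in|kA|$ be general. Then $Z$ contains the image of no component of $\tilde X\setminus\rho^{-1}(U)$, so the cycle $\rho^*Z$ is the strict transform $\tilde Z$. The variety $\bar Z=f(Z)$ has dimension $n-1$ and degree $ka_1$. By B\'ezout's theorem, $\bar Z\cdot V=k\sigma a_1$ in $\PP^{2n}$.

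We compute this number again by reduction to the diagonal. Write $T$ for the tangent bundle of $\PP^{2n}$. The diagonal meets $\bar Z\times V$ in $\bar Z$. So $\bar Z\cdot V$ is the intersection number of the zero section of $T|_{\bar Z}$ with the normal cone of $\bar Z$ in $\bar Z\times V$ \cite[\S6.1]{Fu}. As $T$ is globally generated, every component of this cone contributes a nonnegative number \cite[Theorem 12.1]{Fu}.

Over a dense open subset of $\bar Z$ the cone is the subbundle $T_V\subset T$. Its closure is therefore a component of multiplicity one. On $\tilde Z$, the total space of the kernel of $\rho^*f^*T\to Q$ maps properly and birationally onto this component. Hence the component contributes $c_{n-1}(Q)\cdot\tilde Z$, and
\[
k\,\rho^*A\cdot c_{n-1}(Q)\le k\sigma a_1 .
\]
Now use \eqref{e-nash}.
\end{proof}

\begin{lem}\label{l-defect}
For every $i\ge0$ we have $h^1(\sI_C(i))\le\nu/\sigma+O(d)$, where the implied constant depends only on $n$ and $\sigma$. For $i\ge d$ we have $h^1(\sI_C(i))=0$.
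\end{lem}

\begin{proof}
The second assertion follows from \cite{GLP}: in any characteristic, an integral curve of degree $d$ spanning $\PP^r$ is $(d+2-r)$-regular.

Let $h_C$, $h_B$ and $h_\Gamma$ denote Hilbert functions, and put $G=\sum_{j\ge1}(d-h_\Gamma(j))$. Restriction to $\Gamma$ gives Castelnuovo's inequalities
\[
h_C(i)\ge1+\sum_{j=1}^ih_\Gamma(j),\qquad h^1(\sO_C(i))\le\sum_{j>i}\bigl(d-h_\Gamma(j)\bigr).
\]
By Riemann--Roch,
\[
h^1(\sI_C(i))=di+1-\pi+h^1(\sO_C(i))-h_C(i)\le G-\pi .
\]

We have $h_B(j)-h_B(j-1)\ge\min(j+1,\sigma)$, and hence $h_B(j)\ge\sigma j-\sigma^2$. If $\sigma j<d$, then $h_\Gamma(j)=h_B(j)$ by B\'ezout's theorem. For the largest such $j$ we get $d-h_\Gamma(j)\le\sigma+\sigma^2$. From there on $h_\Gamma$ increases strictly until it reaches $d$. Therefore
\[
G\le\frac{d^2}{2\sigma}+\sigma d+(\sigma+\sigma^2)^2 .
\]
On the other hand, Proposition \ref{p-bezout} and \eqref{e-genus} give
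\begin{equation}\label{e-pi}
\pi-1\ge\frac{d^2-2\nu}{2\sigma}-\frac{(c+2)d}{2}.
\end{equation}
Subtracting proves the first assertion.
\end{proof}

\begin{lem}\label{l-sum}
For $2\le m\le n$ and every integer $t\ge0$,
\[
h^0(X_m,K_{X_m}-tH)\ge\sum_{i>t}\binom{i-t-1}{m-2}\Bigl(h^1(\sO_C(i))-h^1(\sI_C(i))\Bigr).
\]
\end{lem}

\begin{proof}
Put $w_j(i)=h^j(\sO_{X_j}(i))$. Put $u_1(i)=h^1(\sI_C(i))$, and $u_j(i)=h^{j-1}(\sO_{X_j}(i))$ for $j\ge2$. For $j\ge2$ consider
\[
0\to\sO_{X_j}(i-1)\to\sO_{X_j}(i)\to\sO_{X_{j-1}}(i)\to0 .
\]
Let $\delta_j(i)$ be the rank of the connecting map into $H^{j-1}(\sO_{X_j}(i-1))$. Then $\delta_j(i)\le u_{j-1}(i)$. For $j\ge3$ this holds because $u_{j-1}(i)$ is the dimension of the source. For $j=2$ it holds because restrictions of polynomials to $C$ extend to $X_2$.

The rest of the long exact sequence gives
\[
(w_j-u_j)(i-1)-(w_j-u_j)(i)=w_{j-1}(i)-\delta_j(i).
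\]
All terms vanish for large $i$, so
\[
(w_j-u_j)(t)\ge\sum_{i>t}(w_{j-1}-u_{j-1})(i).
\]
Iterating, we see that the sum in the lemma is at most $(w_m-u_m)(t)\le w_m(t)$. Finally $w_m(t)=h^0(K_{X_m}-tH)$ by Serre duality.
\end{proof}

\begin{thm}\label{t-divisor}
Fix integers $n\ge2$, $\sigma_0\ge1$ and $t\ge0$, and put
\[
\varepsilon=\frac1{2\,n!\,(10\sigma_0)^n}.
\]
Let $f$ be admissible with $\nu\le\varepsilon d^2$, and suppose that $f(X)$ lies on an integral $(n+1)$-fold of degree at most $\sigma_0$. If $d$ is large in terms of $n$, $\sigma_0$ and $t$, then $K_{X_m}-tH$ is effective for all $2\le m\le n$. In particular, taking $t=1$, the variety $X$ is of general type.
\end{thm}

\begin{proof}
Let $\sigma\le\sigma_0$ be the degree of the $(n+1)$-fold, and put $l=\lfloor d/(10\sigma)\rfloor$. Since $\nu\le d^2/4$, inequality \eqref{e-pi} gives $\pi-1\ge d^2/(5\sigma)$ for large $d$. Hence
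\[
h^1(\sO_C(i))\ge\pi-1-di\ge\frac{d^2}{10\sigma}\qquad\text{for } i\le l .
\]
Lemmas \ref{l-defect} and \ref{l-sum} now give
\begin{align*}
h^0(K_{X_m}-tH)&\ge\frac{d^2}{10\sigma}\binom{l-t}{m-1}-\bigl(\varepsilon d^2+O(d)\bigr)\binom{d-t-1}{m-1}\\
&\ge\Bigl(\frac1{(m-1)!\,(10\sigma)^m}-\varepsilon\Bigr)d^{m+1}-O(d^m),
\end{align*}
with constants depending only on $n$, $\sigma_0$ and $t$. The coefficient of $d^{m+1}$ is at least $\varepsilon$.
\end{proof}

\begin{thm}\label{t-main}
For integers $n\ge2$ and $t\ge0$ there are constants $\varepsilon>0$ and $d_0$ with the following property. Let $2\le c\le n$, and let $f\colon X\to\PP^{n+c}$ be an admissible morphism from a smooth $n$-fold over any algebraically closed field. Suppose that $d\ge d_0$ and $\nu\le\varepsilon d^2$. Then $K_Y-tH$ is big on the general linear section $Y$ of dimension $n-c+2$. In particular $Y$ is of general type.
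\end{thm}

\begin{proof}
Suppose that $\nu\le d^2/4$, that $d$ is large and that $K_Y-tH$ is not big. By Propositions \ref{p-large} and \ref{p-V}, $f(X)$ lies on an integral $(n+1)$-fold whose degree is at most a constant $\sigma_0(n,t)$. Take $\varepsilon$ from Theorem \ref{t-divisor} for this $\sigma_0$. If $\nu\le\varepsilon d^2$ and $d$ is large, then $K_Y-(t+1)H$ is effective. So $K_Y-tH$ is big, a contradiction.
\end{proof}

\begin{cor}\label{c-main}
The following hold with constants independent of the ground field.
\begin{enumerate}
\item Smooth $n$-folds in $\PP^{n+2}$, $n\ge2$, that are not of general type have degree bounded in terms of $n$.
\item Let $b\ge0$ be an integer. Smooth $n$-folds in $\PP^{2n}$, $n\ge2$, whose general surface section $S$ has $K_S^2\le b$ have degree bounded in terms of $n$ and $b$. With $b=9$ this covers all those for which $S$ is not of general type.
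\item There are $\varepsilon>0$ and $d_0$ such that, for every smooth surface of degree $d\ge d_0$ in projective space that is not of general type, the general projection to $\PP^4$ has more than $\varepsilon d^2$ double points.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (1) and (3) are the cases $c=2$ and $n=c=2$ of Theorem \ref{t-main}. For (2) take $c=n$ and $t=n+3+b$. On $S$ we have $K_S=A-(n+3)H$. If $K_S-tH$ is big, intersecting with $A$ gives $a_2>(t+n+3)a_1$. Then $K_S^2>a_2-2(n+3)a_1>ba_1\ge b$.
\end{proof}

\begin{example}
The order $d^2$ in (3) cannot be improved. Blow up $\PP^2$ in the base points of a general pencil of curves of degree $e\ge2$, and embed the result by $\PP^1\times\PP^2\subset\PP^5$. This rational surface has $d=2e+1$, $HK=e^2-3e-3$ and $K^2=9-e^2$. The double point formula
\begin{equation}\label{e-dp}
d^2-2\nu=10d+5HK+2K^2-12\chi(\sO)
\end{equation}
gives $\nu=(d-1)(d-3)/8$.
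\end{example}

\section{The bound for surfaces}\label{s-bound}

Now let $S\subset\PP^4$ be a smooth surface of degree $d$, and let $s$ be the minimal degree of a surface containing its general hyperplane section $C$. The following lemma goes back to Roth. Sharper versions in positive characteristic are due to Bonacini \cite{Bo}.

\begin{lem}\label{l-roth}
If $d>s^2$, then $S$ lies on a hypersurface of degree $s$.
\end{lem}

\begin{proof}
Let $\Pi$ be a general plane. Then $\Gamma=S\cap\Pi$ lies on an integral curve of degree $s$. By B\'ezout's theorem it lies on no other curve of degree at most $s$.

Blow up $\Pi$ to obtain a fibration over $\PP^1$ by hyperplanes $H_\lambda$. The forms of degree $s$ on the fibers that vanish on the strict transform of $S$ form a nonzero subbundle $\sF$ of the direct image of $\sO(s)$. An element of the fiber $\sF_\lambda$ vanishes on $(S\cap H_\lambda)\setminus\Pi$, whose closure contains $\Gamma$. A nonzero element cannot vanish on $\Pi$: dividing by the highest possible power of the equation of $\Pi$ would give a curve of degree less than $s$ through $\Gamma$.

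So restriction to $\Pi$ gives a map $\sF\to H^0(\sI_{\Gamma/\Pi}(s))\otimes\sO_{\PP^1}=\sO_{\PP^1}$ that is injective on every fiber. It is therefore an isomorphism. A nonzero global section of $\sF$ is a form of degree $s$ on $\PP^4$ vanishing on $S$.
\end{proof}

\begin{prop}\label{p-cubic}
Suppose that the minimal degree of a hypersurface containing $S$ is $s\ge2$, and put $g=d^2/s+sd-a_1$. Then
\[
0\le g\le\frac{(s-1)^2}{s}\,d
\]
and
\[
K^2+(10-s)a_1-25d-d^2\ \ge\ \frac{d^3}{s^2}-\Bigl(1+\frac2s\Bigr)dg-\frac{g^2}{(s-1)d}.
\]
\end{prop}

\begin{proof}
In characteristic $0$ the bounds on $g$ are in \cite{EP}. The lower one is Lemma \ref{l-halphen}. For the upper one, let $V\supset S$ be a hypersurface of degree $s$. The differential of its equation is a nonzero map $N\to\sO_S(s)$. On a blowup of $S$ its image is a line bundle, of class $H+q$ say. Here $(s-1)H-q$ is effective, while $q$ and $\alpha=A-2H$ are nef. Hence
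\[
d^2=(H+\alpha-q)(H+q)=d+\alpha H+\alpha q-q^2\le d+s(a_1-2d),
\]
which is the upper bound.

Now blow up $\PP^4$ along $S$, with exceptional divisor $E$. We have
\[
H^3E=0,\quad H^2E^2=-d,\quad HE^3=-a_1,\quad E^4=d^2-a_2 .
\]
The strict transform $\tilde V$ has class $sH-E$. On $\tilde V$ we therefore get
\[
H^3=s,\quad H^2E=d,\quad HE^2=a_1-sd,\quad E^3=a_2-d^2-sa_1 .
\]
Since $a_2=K^2+10a_1-25d$, the left side of the asserted inequality is $E^3$.

On $\tilde V$ put $E_0=E-(d/s)H$. Then $H^2E_0=0$, $HE_0^2=-g$ and
\[
E^3=d^3/s^2-3dg/s+E_0^3 .
\]
A smooth variety of degree $d$ is cut out, as a scheme, by forms of degree $d$ \cite[proof of Theorem 1]{Mu}. So $P=dH-E=uH-E_0$ is nef, where $u=d-d/s$. By (KT) we have $(P^2H)^2\ge(PH^2)(P^3)$, that is,
\[
(u^2s-g)^2\ge us\,(u^3s-3ug-E_0^3).
\]
Thus $E_0^3\ge-ug-g^2/(us)$. Substituting this in the formula for $E^3$ proves the claim.
\end{proof}

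\begin{thm}\label{t-90}
Let $S\subset\PP^4$ be a smooth surface not of general type, in any characteristic. Assume that $S$ is not a quasi-elliptic surface with $\chi(\sO_S)<0$. Then $d\le90$. In particular this holds for all rational surfaces.
\end{thm}

The excluded surfaces can occur only in characteristics $2$ and $3$. Their degree is bounded by Corollary \ref{c-main}.

\begin{proof}
By the classification of surfaces \cite{BM} we have $K^2\le9$ and $K^2-6\chi(\sO_S)\le3$. Since $a_1=HK+5d$, formula \eqref{e-dp} gives
\begin{equation}\label{e-a}
5a_1\ge d^2+15d-6 .
\end{equation}
Assume $d\ge91$, and let $s$ be the minimal degree of a surface containing $C$.

Suppose first that $s\ge6$. Lemma \ref{l-halphen} and \eqref{e-a} give
\[
\frac ds+s\ge\frac d5+3-\frac6{5d}>\frac d6+6 .
\]
The left side is convex in $s$ and equals $d/6+6$ at $s=6$ and at $s=d/6$. So $s>d/6$. Put $j=\lfloor d/6\rfloor\ge15$. By \eqref{e-a} we have $jd\le a_1-4d=2\pi-2$. As $j<s$, Clifford's theorem gives
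\[
\binom{j+3}{3}\le h^0(\sO_C(j))\le\frac{jd}2+1 .
\]
Hence $j^2+6j+11\le3d\le18j+15$, which is false for $j\ge15$.

So $s\le5$. By Lemma \ref{l-roth}, $s$ is also the minimal degree of a hypersurface containing $S$. We have $s\ge2$, since otherwise $K^2=d(d-4)^2>9$. Moreover $0\le g\le9d/4$. The upper bound follows from Proposition \ref{p-cubic} for $s\le4$, and from \eqref{e-a} for $s=5$.

Since $a_1\le d^2/s+sd$, the left side of the second inequality of Proposition \ref{p-cubic} is at most $(10/s-2)d^2+9$. Therefore
\[
\frac{d^3}{s^2}\le\Bigl(\frac14+\frac{29}{2s}\Bigr)d^2+6d+9 .
\]
It follows that
\[
d\le\frac{s^2}4+\frac{29s}2+\frac{s^2(6d+9)}{d^2}<81,
\]
a contradiction.
\end{proof}

\section{Lifting}\label{s-lift}

In \cite{BEL} a tangent space computation is needed to lift the surface found in characteristic $2$. In all but finitely many characteristics a lift always exists.

\begin{cor}
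There is a number $p_0$ such that every smooth surface $S\subset\PP^4$ not of general type, over an algebraically closed field $k$ of characteristic $p>p_0$, lifts to a smooth surface in $\PP^4$ in characteristic $0$. The lift is not of general type, and it is geometrically rational if $S$ is rational.
\end{cor}

\begin{proof}
By Corollary \ref{c-main} the degree is bounded independently of $p$, and hence so is the sectional genus. From $(K+5H)^2>0$ and $K^2\le9$ we get bounds on $K^2$. Then \eqref{e-dp} bounds $\chi(\sO_S)$. So only finitely many Hilbert polynomials occur in all characteristics together.

The union of the corresponding Hilbert schemes of $\PP^4_\ZZ$ is of finite type over $\ZZ$. By generic flatness it is flat over all primes greater than some $p_0$. For such a prime, each of its $k$-points extends to a point over a discrete valuation ring that is finite over the Witt vectors of $k$. The resulting family is smooth, because its special fiber is.

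By semicontinuity, the plurigenera of the generic fiber are at most those of $S$. So the generic fiber is not of general type. If $S$ is rational, the generic fiber has vanishing plurigenera and $\chi(\sO)=1$, and Castelnuovo's criterion applies.
\end{proof}

\begin{thebibliography}{BOSS}

\bibitem[AT]{AT} M.~Aprodu and M.~Toma, \emph{Boundedness for some rationally connected threefolds in $\PP^6$}, arXiv:1407.6540.

\bibitem[BEL]{BEL} H.-C.~Graf v.~Bothmer, C.~Erdenberger and K.~Ludwig, \emph{A new family of rational surfaces in $\PP^4$}, arXiv:math/0404492.

\bibitem[BF]{BF} R.~Braun and G.~Fl{\o}ystad, \emph{A bound for the degree of smooth surfaces in $\PP^4$ not of general type}, Compositio Math. 93 (1994), 211--229.

\bibitem[BM]{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, II}, in: Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977, 23--42.

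\bibitem[Bo]{Bo} P.~Bonacini, \emph{On the lifting problem in $\PP^4$ in characteristic $p$}, arXiv:1109.1738.

\bibitem[BOSS]{BOSS} R.~Braun, G.~Ottaviani, M.~Schneider and F.-O.~Schreyer, \emph{Boundedness for nongeneral-type $3$-folds in $\PP^5$}, in: Complex Analysis and Geometry, Plenum, 1993, 311--338.

\bibitem[CD]{CD} C.~Ciliberto and V.~Di Gennaro, \emph{Boundedness for low codimensional subvarieties}, in: Algebraic Transformation Groups and Algebraic Varieties, Springer, 2004, 9--14.

\bibitem[DS]{DS} W.~Decker and F.-O.~Schreyer, \emph{Non-general type surfaces in $\PP^4$: some remarks on bounds and constructions}, J. Symbolic Comput. 29 (2000), 545--582.

\bibitem[EFG]{EFG} Ph.~Ellia, D.~Franco and L.~Gruson, \emph{Smooth divisors of projective hypersurfaces}, arXiv:math/0507409.

\bibitem[EP]{EP} G.~Ellingsrud and C.~Peskine, \emph{Sur les surfaces lisses de $\PP^4$}, Invent. Math. 95 (1989), 1--11.

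\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[GLP]{GLP} L.~Gruson, R.~Lazarsfeld and C.~Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. 72 (1983), 491--506.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem[Sa]{Sa} P.~Sabatino, \emph{Boundedness for threefolds in $\PP^6$ containing a smooth ruled surface as hyperplane section}, Rev. Mat. Complut. 18 (2005), 363--375.

\bibitem[Sc]{Sc} M.~Schneider, \emph{Boundedness of low-codimensional submanifolds of projective space}, Internat. J. Math. 3 (1992), 397--399.

\end{thebibliography}

\end{document}
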